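# THE OPTIMAL GROWTH OF HOLOMORPHIC FUNCTIONS UNBOUNDED ON CURVES OF FINITE LENGTH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Globevnik proved that every pseudoconvex domain in $\mathbb C^N$, $N\ge2$, carries a holomorphic function $f$ whose sublevel sets $\{\Re f\le L\}$ contain only long paths towards the boundary. We determine how large $f$ has to be. Paths can be forced to have length $A$ with a function of size $\exp\exp(CA^2)$, and the exponent $2$ is optimal. On a strictly pseudoconvex domain, $\Re f$ can be unbounded above on all divergent paths of finite length, with $|f|\le\exp\exp h(\operatorname{dist}(\cdot,bD))$, exactly when $\int_0\sqrt{h(t)/t}\,dt=\infty$. The same condition governs complete complex hypersurfaces. In particular, no bounded holomorphic function on the ball has all its level sets complete, which answers a question of Alarcón.

## 1. Introduction and the main results

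Let $D\subset\mathbb C^N$, $N\ge2$, be a domain, and let $\delta(z)$ be the distance from $z$ to $bD$. A path $p\colon[0,1)\to D$ is *divergent* if it eventually leaves each compact subset of $D$. A closed complex submanifold of $D$ is *complete* if its divergent paths have infinite length. A *hypersurface* is a nonempty closed complex submanifold of codimension one. Strictly pseudoconvex domains are bounded and have $C^2$ boundary.

Yang [Y] asked whether bounded complete complex submanifolds exist. Jones [J] found the first examples, and Alarcón and López [AL] found embedded ones in $\mathbb C^2$. Globevnik obtained complete hypersurfaces in the ball [G1], and then in every pseudoconvex domain [G2]. The main theorem of [G2] concerns an exhaustion $D_1\subset\subset D_2\subset\subset\cdots$ of a pseudoconvex domain $D$ by open sets and an increasing sequence $A_n$. It provides a holomorphic function $f$ on $D$ with the following property.

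**(P)** *For each $L<\infty$ and all sufficiently large $n$, every path in $\{\Re f\le L\}$ from $D_1$ to $D\setminus D_n$ is longer than $A_n$.*

Later work produced functions without critical points whose level sets are complete, on the ball [A1] and on Stein manifolds [AF]. Charpentier and Kosiński [CK] showed that a generic holomorphic function maps every divergent path of finite length onto a dense set. These constructions use Runge-type approximation and give no bound on the function. Alarcón [A2, Problem 3] asked whether a *bounded* holomorphic function on the ball can have all its level sets complete.

Our first result adds an optimal growth bound to Globevnik's theorem.

**THEOREM 1.1.** *Let $D\subset\mathbb C^N$, $N\ge2$, be a pseudoconvex domain. Let $D_n$ be an exhaustion of $D$ by nonempty relatively compact open sets such that the $\mathcal O(D)$-hull of $\overline D_n$ lies in $D_{n+1}$. There are constants $c_n,C_n>0$, depending only on $D$ and the exhaustion, such that the following holds for every nondecreasing sequence $A_n\ge1$.*

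*(i) There is a holomorphic function $f$ on $D$ satisfying* (P) *and*
$$\sup_{D_n}|f|\le\exp\exp(C_nA_n^2)\qquad(n\in\mathbb N).$$

*(ii) If the $D_n$ are strictly pseudoconvex domains, then every holomorphic function $f$ on $D$ satisfying* (P) *obeys*
$$e^e+\sup_{D_n}|f|\ge\exp\exp(c_nA_n^2)\quad\text{for all large }n.$$

Every exhaustion has a subsequence satisfying the hull condition, so (i) contains the main theorem of [G2]. Every pseudoconvex domain has an exhaustion as in (ii).

On strictly pseudoconvex domains we find the exact threshold in terms of the boundary distance.

**THEOREM 1.2.** *Let $D\subset\mathbb C^N$, $N\ge2$, be strictly pseudoconvex and let $h\colon(0,\infty)\to[0,\infty)$ be nonincreasing. The following are equivalent.*

*(a)* $\displaystyle\int_0^1\sqrt{h(t)/t}\;dt=\infty$.

*(b) There is a holomorphic function $f$ on $D$ with*
$$|f(z)|\le\exp\exp h(\delta(z))\qquad(z\in D)\tag{1.1}$$
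*whose real part is unbounded above on each divergent path of finite length.*

*(c) Some holomorphic function $f\not\equiv0$ satisfying (1.1) vanishes on a complete hypersurface of $D$.*

*(d) There is a complete closed complex submanifold $X\subset D$ of positive dimension with $\operatorname{Vol}(X\cap\{\delta>t\})=O(e^{h(t)}/t)$ as $t\to0$.*

For instance, if $h(t)=t^{-1}(\log(1/t))^{-\gamma}$ for small $t$, these statements hold precisely when $\gamma\le2$. Taking $h=0$ shows that no complete $X$ satisfies the Blaschke condition $\int_X\delta<\infty$. The necessity of (a) also has a version that needs no pseudoconvexity.

**COROLLARY 1.1.** *Let $D\subset\mathbb C^N$, $N\ge2$, be a bounded domain with $C^2$ boundary. Let $f$ be a nonconstant holomorphic function satisfying (1.1), where $h$ is nonincreasing and fails (a). Then some level set of $f$ is a hypersurface that is not complete. In particular, this holds if $f$ is bounded.*

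Thus Alarcón's question has a negative answer. We do not know whether (a) implies (b) on all weakly pseudoconvex domains with $C^2$ boundary. We also do not claim that our functions have the additional properties obtained in [A1], [AF], [CK].

From [AL], [G1], [AGL] we take the principle that a layer of thickness $t$ can force a detour of length $\sqrt t$. We replace Runge approximation in several variables by explicit sums of peak functions, grouped into boundedly many families as in [HS], [L], [Fo]. This makes the *modulus* of a function large on a system of walls. To control the *real part*, we compose with a polynomial $G$ of one variable for which a component of $\{\Re G>0\}$ is a long fractal corridor. Functions of slow growth with long asymptotic curves go back to [GE] and [T], but we need a different, quantitative construction. The lower bounds use a weighted Caccioppoli inequality. Arguments of this type are known to give lower bounds for the intrinsic volume growth of bounded complete minimal submanifolds; see [K], [BFP].

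Below, $c$ and $C$ are positive constants whose values may change from line to line.

## 2. The main lemma. Construction of the functions

Let $\rho$ be a real $C^1$ function on $\mathbb C^M$ such that, for some $c_0,C_0>0$ and all $z,\zeta$,
$$c_0|z-\zeta|^2\le\rho(z)-\rho(\zeta)-d\rho(\zeta)(z-\zeta)\le C_0|z-\zeta|^2.\tag{2.1}$$

**LEMMA 2.1.** *There are constants $c,C,n_0$, depending only on $\rho$, with the following property. Let $-1\le a<b\le0$ and $\tau=b-a$. Let $n\ge n_0$ be an integer and let $K\ge e$. Then there is an entire function $\Phi$ on $\mathbb C^M$ such that*

*(i) $|\Phi|\le1/K$ on $\{\rho\le a\}$;*

*(ii) $\log|\Phi|\le(2^n/\tau)^C(1+\rho^+)\log K$ on $\mathbb C^M$;*

*(iii) every path in $\{\Re\Phi<K\}$ from $\{\rho\le a\}$ to $\{\rho\ge b\}$ has length at least $c\sqrt{n\tau}$.*

The lemma is proved in Sections 3–5. We first derive the existence statements from it.

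**Proof of Theorem 1.1(i).** For $n\ge2$, the compact set $bD_n$ misses the hull of $\overline D_{n-1}$. Taking high powers of finitely many separating functions, we get a holomorphic map $F_n\colon D\to\mathbb C^{M_n}$ with $|F_n|^2\le1$ on $\overline D_{n-1}$ and $|F_n|^2\ge2$ on $bD_n$.

We define $f_n=\Phi_n\circ F_n$ inductively. The function $\Phi_n$ comes from Lemma 2.1 with $\rho(w)=|w|^2-2$, $a=-1$, $b=0$, the integer $\lceil B_nA_n^2\rceil$, and
$$K=K_n=2^n+\sum_{2\le i<n}\sup_{\overline D_n}|f_i|.$$
The derivative of $F_n$ is bounded on $\overline D_n$. Hence we can choose $B_n$, independently of the sequence $(A_i)$, so that every path in $\overline D_n\cap\{\Re f_n<K_n\}$ from $D_1$ to $bD_n$ is longer than $A_n$.

Since $|f_n|\le2^{-n}$ on $\overline D_{n-1}$, the sum $f=\sum_{n\ge2}f_n$ is holomorphic on $D$. On $\overline D_n\cap\{\Re f\le L\}$ we have $\Re f_n\le L+1+K_n-2^n$, which is less than $K_n$ for large $n$. This proves (P).

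For $i\le n$, Lemma 2.1(ii) gives
$$\log|f_i|\le C_{i,n}\exp(C_i'A_i^2)\log K_i\quad\text{on }\overline D_n,$$
with constants independent of the sequence $(A_i)$. As $1\le A_i\le A_n$, induction yields $\log\log K_n\le C_n''A_n^2$. The bound on $f$ follows. ∎

**Remark.** This proof applies unchanged to a Stein manifold with any Riemannian metric.

**Proof of (a)⇒(b) in Theorem 1.2.** By Fornæss' embedding theorem [F], there are a bounded strictly convex domain $\Omega\subset\mathbb C^M$ with $C^2$ boundary and a holomorphic map $F$ from a neighbourhood of $\overline D$ to $\mathbb C^M$ such that $F(D)\subset\Omega$ and $F(bD)\subset b\Omega$. Assume that $0\in\Omega$, and let $\rho=\mu^2-1$, where $\mu$ is the Minkowski functional of $\Omega$. Away from the origin, the Hessian of $\rho$ is positive definite and homogeneous of degree zero, so (2.1) holds.

The Hopf lemma gives $-\rho\circ F\ge c_1\delta$. Put $\tilde h(t)=h(t/c_1)$. The map $F$ takes divergent paths of finite length to paths of the same kind in $\Omega$. It therefore suffices to construct $f$ on $\Omega$ with the bound $|f|\le\exp\exp\tilde h(-\rho)$.

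Let $h_0=0$ and $h_j=\tilde h(2^{-j})$ for $j\ge1$. By (a), $\sum_j2^{-j/2}\sqrt{h_j}=\infty$. Since $\sqrt{h_j}\le\sum_{i\le j}\sqrt{h_i-h_{i-1}}$, we also have
$$\sum_j2^{-j/2}\sqrt{h_j-h_{j-1}}=\infty.$$
For a large constant $C_1$, put $n_j=\lfloor(h_j-h_{j-1})/C_1\rfloor$ and $J=\{j:n_j\ge\max(j,n_0)\}$. The indices outside $J$ contribute a convergent series, so
$$\sum_{j\in J}\sqrt{2^{-j}n_j}=\infty.\tag{2.2}$$
All indices below belong to $J$. Set
$$K_j=\exp\exp\Big(C_1\sum_{i<j}n_i\Big),\qquad K_j^*=\exp\exp\Big(C_1\sum_{i\le j}n_i\Big).$$
Let $\Phi_j$ be given by Lemma 2.1 with $a=-2^{-j}$, $b=-2^{-j-1}$, $n=n_j$ and $K=K_j$. Since $n_j\ge j$, we can fix $C_1$, depending only on $\rho$, so that $K_j^*\ge4K_j$ and $|\Phi_j|\le K_j^*/4$ on $\Omega$. Then $\sum1/K_j\le1$, and $f=\sum\Phi_j$ is holomorphic on $\Omega$.

Given $z\in\Omega$, let $j$ be the largest index with $-\rho(z)<2^{-j}$. Then
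$$|f(z)|\le K_j^*/3+1\le K_j^*\le\exp\exp h_j\le\exp\exp\tilde h(-\rho(z)).$$
If there is no such index, then $|f(z)|\le1$.

Consider a divergent path on which $\Re f\le L$. For all large $j$ it has a subpath that crosses the shell $\{-2^{-j}\le\rho\le-2^{-j-1}\}$ and stays in it. These subpaths can be chosen not to overlap. On the $j$-th one, $\Re\Phi_j\le L+1+K_j/3<K_j$ if $j$ is large. By Lemma 2.1(iii) and (2.2), the path has infinite length. ∎

## 3. Proof of Lemma 2.1. Reduction to one variable

We deduce Lemma 2.1 from the following statement about polynomials.

**LEMMA 3.1.** *There is an absolute constant $C_2$ with the following property. Let $n\ge1$, $Q\ge2^n$, and $1=r_0<r_1<\dots<r_n$ with $r_j/r_{j-1}\ge Q^{C_2}$. Then there is a polynomial $G$ on $\mathbb C$ such that*

*(i) $|G-1|\le1/10$ on the disc $\{|w-1|\le Q^{-C_2}\}$;*

*(ii) $\log|G(w)|\le Q^{C_2}\log(2+|w|)$ for all $w$;*

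*(iii) if a path starts in this disc and $\Re G>0$ along it, then $\int|dw|/|w|\ge Q$ over each subpath that joins $\{|w|\le r_j/2\}$ to $\{|w|\ge2r_j\}$, where $1\le j\le n$.*

**Proof of Lemma 2.1, assuming Lemma 3.1.**

*Step 1. Peak functions.* We claim that there are $m\in\mathbb N$ and $B\ge1$, depending only on $\rho$, with the following property. For each $\lambda>0$ there are entire functions $S_1,\dots,S_m$ such that
$$|S_\nu|\le e^{\lambda\rho}\quad\text{on }\mathbb C^M,\tag{3.1}$$
and such that each closed ball of radius $s=\lambda^{-1/2}$ has an index $\nu$ with
$$|S_\nu|\ge e^{\lambda\rho-B}\quad\text{on that ball}.\tag{3.2}$$

Let $l_\zeta$ be a complex affine function with real part $\rho(\zeta)+d\rho(\zeta)(z-\zeta)$. By (2.1),
$$e^{-C_0|z-\zeta|^2/s^2}\le|e^{\lambda l_\zeta(z)}|\,e^{-\lambda\rho(z)}\le e^{-c_0|z-\zeta|^2/s^2}.$$
For an integer $q$, split $s\mathbb Z^{2M}$ into the $m=q^{2M}$ cosets of $qs\mathbb Z^{2M}$, and sum $e^{\lambda l_\zeta}$ over each coset. Each sum is bounded by $Ce^{\lambda\rho}$.

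A ball of radius $s$ lies within distance $(1+\sqrt M)s$ of some lattice point $\zeta$. On the ball, the term belonging to $\zeta$ has modulus at least $ce^{\lambda\rho}$, with $c$ independent of $q$. If $q$ is large, the other terms of its coset total at most half of this. Dividing the sums by a constant proves the claim.

*Step 2. The walls.* Put
$$\lambda=B(6n+6)/\tau,\qquad\psi=\lambda(\rho-a)/B.$$
Thus $\psi=0$ where $\rho=a$, and $\psi=6n+6$ where $\rho=b$. Since $\lambda\ge n$, we may assume that $\lambda$ is large by increasing $n_0$. For $1\le j\le n$, let $\nu(j)\equiv j\pmod m$ and define
$$P_j=e^{-\lambda a-6Bj}S_{\nu(j)},\qquad k_j=22^j\lceil\lambda\rceil^2,\qquad g=1+\sum_{j=1}^nP_j^{k_j}.$$
By (3.1) and the Cauchy estimates on balls of radius $1/\lambda$,
$$|P_j|\le e^{B(\psi-6j)}\ \text{ on }\mathbb C^M,\qquad|dP_j|\le C\lambda e^{B(\psi-6j)}\ \text{ on }\{\rho\le0\}.\tag{3.3}$$

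Let $W_j$ be the set of points where $2\le\psi-6j\le5$ and $|S_{\nu(j)}|\ge e^{\lambda\rho-B}$. On $W_j$,
$$|P_j|^{k_j}\ge e^{Bk_j(\psi-6j-1)}\ge e^{Bk_j}.$$
Also on $W_j$, we have $k_i(\psi-6i)<0$ for $i>j$, while for $i<j$
$$k_i(\psi-6i)\le11(j-i)22^{-(j-i)}k_j\le k_j/2.$$
Consequently $|g-P_j^{k_j}|\le ne^{Bk_j/2}\le\frac12|P_j|^{k_j}$ on $W_j$. The same inequalities and (3.3) give
$$|dg|\le C\lambda k_n|g|\quad\text{on }W_j.\tag{3.4}$$
Put $r_j=e^{3Bk_j}$ for $1\le j\le n$. At points of $W_j$ we then have
$$|g|\le r_j/2\ \text{ if }\psi=6j+2,\qquad|g|\ge2r_j\ \text{ if }\psi=6j+5.\tag{3.5}$$

*Step 3. The function $\Phi$.* Let $Q=\lambda^2k_n$. For large $n_0$ we have $Q^{C_2}\le e^{\lambda^2}\le r_j/r_{j-1}$, so Lemma 3.1 provides a polynomial $G$. Define
$$\Phi=K\,\big[4\,G(g)\,(1-G(g))\big]^{\lceil2\log_2K\rceil}.$$
On $\{\rho\le a\}$ we have $|g-1|\le ne^{-6Bk_1}\le Q^{-C_2}$. Hence $|G(g)-1|\le1/10$ there, and the bracket has modulus less than $1/2$. This proves (i).

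Statement (ii) follows from Lemma 3.1(ii) and the estimates
$$Q\le(2^n/\tau)^C,\qquad\log(2+|g|)\le\log(n+3)+k_n\lambda(1+\rho^+).$$

Let $p$ be a path as in (iii). Where $\Re G(g)=1/2$, the bracket equals $4|G(g)|^2\ge1$, so $\Phi$ is real and at least $K$. Therefore $\Re G(g)>1/2$ all along $p$, and Lemma 3.1(iii) applies to $g\circ p$.

For $0\le i<\lfloor n/m\rfloor$, let $p_i$ be the part of $p$ between its first visits to the levels $\psi=6im+6$ and $\psi=6(i+1)m+6$. Suppose that $p_i$ is shorter than $s$. By (3.2), there is a $j$ with $im<j\le(i+1)m$ such that $|S_{\nu(j)}|\ge e^{\lambda\rho-B}$ along $p_i$. So $p_i$ has a subpath in $W_j$ from $\psi=6j+2$ to $\psi=6j+5$.

By (3.4), (3.5) and Lemma 3.1(iii), this subpath has length at least $Q/(C\lambda k_n)=\lambda/C>s$. This is a contradiction. Hence $p$ has length at least $\lfloor n/m\rfloor\lambda^{-1/2}\ge c\sqrt{n\tau}$. ∎

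## 4. Proof of Lemma 3.1, Part 1

The polynomial $G$ will be a product of powers of rescaled copies of one model. It is essential that the ratio $\kappa$ below does not depend on the length of the corridor. Write $\Sigma_\omega=\{w\ne0:|\arg w|<\omega\}$.

**LEMMA 4.1.** *There are an integer $\kappa\ge2$ and constants $c,C>0$ such that, for every sufficiently small $\omega>0$, one can find*

- *an integer $\ell$ with $\omega^{-1}\le\ell\le\omega^{-C}$,*
- *a polynomial $R$ of degree $(\kappa-1)\ell$ with $R(0)=1$,*
- *a domain $U$ in the right half-plane, bounded by two arcs from $0$ to $\infty$, that coincides with $\Sigma_\omega$ outside $\{|w-1|<1/4\}$,*

*with the following properties.*

*(i) The zeros of $R$ lie in $\{\omega^C\le|w|\le\omega^{-C}\}\setminus\overline U$.*

*(ii) Let $\theta$ be the continuous argument of $R$ on $\overline U$ with $\theta(0)=0$. Then $|\ell\arg w+\theta(w)|\ge1/4$ on $bU\setminus\{0\}$. As $w\to\infty$ in $\overline U$, the difference $\theta(w)-(\kappa-1)\ell\arg w$ has a limit $\theta_\infty$, and $|\theta_\infty|\le1/20$.*

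*(iii) Every path in $U$ from $\{|w|\le1/2\}$ to $\{|w|\ge2\}$ has length at least $\omega^{-c}$.*

**Proof of Lemma 3.1, assuming Lemma 4.1.** Take $\omega=Q^{-C_3}$, with $C_3$ so large that Lemma 4.1 applies and $\omega^{-c}\ge2Q$. Put
$$G_1(w)=w^\ell\prod_{j=1}^nR(w/r_j)^{\kappa^{j-1}},\qquad G=G_1^{10}.$$
The numbers $\ell$, $\kappa^n$ and $\omega^{-C}$ are bounded by fixed powers of $Q$. Factoring $R$ and using Lemma 4.1(i), we obtain Lemma 3.1(ii) for large $C_2$. Denoting the leading coefficient of $R$ by $b$, we also obtain, for large $C_2$,
$$\begin{aligned}|\log R(x)|&\le\kappa^{-n}/1000&&\text{if }|x|\le Q^{-C_2/2},\\ \big|\log\big(R(x)/(bx^{(\kappa-1)\ell})\big)\big|&\le\kappa^{-n}/1000&&\text{if }|x|\ge Q^{C_2/2}.\end{aligned}\tag{4.1}$$
Extend $\theta$ continuously to the parts of the right half-plane where one of these two conditions on $|x|$ holds.

The circles $|w|=\sqrt{r_jr_{j+1}}$, $1\le j<n$, divide the plane into closed regions $E_1,\dots,E_n$, with $r_j\in E_j$. Let $U^*$ be the domain that agrees with $r_jU$ in $E_j$. This is consistent, because near the dividing circles all these domains equal $\Sigma_\omega$. The function
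$$\theta^*(w)=\ell\arg w+\sum_{i=1}^n\kappa^{i-1}\theta(w/r_i)$$
is a continuous argument of $G_1$ on $\overline{U^*}\setminus\{0\}$.

For $w\in E_j$, the estimates (4.1) apply to every factor with $i\ne j$. Since $1+(\kappa-1)\sum_{i<j}\kappa^{i-1}=\kappa^{j-1}$, we get
$$\Big|\theta^*(w)-\kappa^{j-1}\big(\ell\arg w+\theta(w/r_j)\big)\Big|\le\kappa^{j-1}|\theta_\infty|+\frac1{1000}.$$
By Lemma 4.1(ii), it follows that
$$|\theta^*|\ge\tfrac14-\tfrac1{20}-\tfrac1{1000}>\tfrac\pi{20}\quad\text{on }bU^*\setminus\{0\}.\tag{4.2}$$

The disc $|w-1|\le1/(1000\ell)$ lies in $U^*$. On it, (4.1) gives $|G-1|\le1/10$ and $|\theta^*|<\pi/20$. After increasing $C_2$, this proves (i).

Now let a path start in this disc, with $\Re G>0$ along it. The path misses $0$, since $G(0)=0$. While it stays in $\overline{U^*}$, the continuous argument $10\theta^*$ of $G$ stays in $(-\pi/2,\pi/2)$. By (4.2), the path never leaves $U^*$.

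A subpath as in (iii) contains a crossing of the annulus $\{r_j/2\le|w|\le2r_j\}$ that stays in the annulus, and hence in $r_jU$. By Lemma 4.1(iii), $\int|dw|/|w|\ge\omega^{-c}/2\ge Q$ along this crossing. ∎

## 5. Proof of Lemma 3.1, Part 2. The fractal corridor

We now prove Lemma 4.1. Throughout this section, $\omega$ is sufficiently small.

*Step 1. The domain $U$.* Fix a quasiconformal homeomorphism $\Theta$ of $\mathbb C$ that is the identity outside the unit disc and for which $\Theta([-1,1])$ has Hausdorff dimension greater than some $d>1$.

Such a map is given by the construction of Gehring and Väisälä [GV]. In the open unit disc, choose four disjoint closed discs of radius $1/5$ with real centres, and four disjoint closed discs of radius $1/3$. Take a diffeomorphism, supported in the unit disc, that maps the former to the latter by dilations and translations. Repeat this inside each small disc, indefinitely. The dilatation does not increase, and the limit maps a Cantor subset of $[-1,1]$ onto a self-similar set of dimension $\log4/\log3$.

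For $0<s\le1$, put $\Theta_s(\zeta)=s\Theta(\zeta/s)$. By Mori's theorem, a $K$-quasiconformal self-map of the unit disc fixing $0$ is Hölder continuous with exponent $1/K$ and constant $16$ [Ah]. We use two standard consequences, with $C$ and $\alpha\in(0,1)$ independent of $s$. First,
$$|\Theta_s^{\pm1}(\zeta)-\Theta_s^{\pm1}(\zeta')|\le C|\zeta-\zeta'|^\alpha\qquad(|\zeta-\zeta'|\le1).\tag{5.1}$$
Second, let $V$ be a simply connected hyperbolic domain on the sphere. Then the hyperbolic distances satisfy
$$\operatorname{dist}_{\Theta_s(V)}(\Theta_s\zeta,\Theta_s\zeta')\le C\big(1+\operatorname{dist}_V(\zeta,\zeta')\big).\tag{5.2}$$

Choose $\beta\in(0,1/2)$ with $\beta<(1-\beta)\alpha(d-1)$, and let $s=\omega^\beta$. We use the coordinate
$$\zeta=\frac{w-1}{w+1}.$$
In this coordinate $\Sigma_\omega$ is a convex lens $L$ with vertices $\pm1$, contained in $\{|\Im\zeta|<\omega\}$. Let $U$ be the domain that corresponds to $\Theta_s(L)$. It has the form required in Lemma 4.1.

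To prove (iii), take a path as in that statement, and let $\Lambda$ be its length in the $\zeta$-plane. Its preimage under $\Theta_s$ crosses $L$ from $\Re\zeta\le-1/3$ to $\Re\zeta\ge1/3$, so it passes within $\omega$ of each point of $[-s,s]$. Hence every point of $s\Theta([-1,1])$ is within $s\eta$ of the path, where $\eta=C(\omega/s)^\alpha$.

It follows that $\Theta([-1,1])$ is covered by at most $1+\Lambda/(s\eta)$ discs of radius $2\eta$. By the choice of $d$, this number is at least $\eta^{-d}$. Therefore
$$\Lambda\ge\tfrac12s\eta^{1-d}\ge c\,\omega^{\beta-(1-\beta)\alpha(d-1)}.$$
The exponent is negative, and $|d\zeta|\le2|dw|$ in the right half-plane. This proves (iii).

*Step 2. A polynomial whose argument distinguishes the two sides.* Fix $p>\alpha^{-2}$ and let $\varepsilon=\omega^p$. Denote by $L_r$ the open $r$-neighbourhood of $L$, and put
$$T=\Theta_s(L_{3\varepsilon}),\qquad Y=\Theta_s(\overline{L_\varepsilon}).$$
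Let $v$ be the bounded harmonic function on $T$ whose boundary value at $\Theta_s(\zeta)$ is the sign of $\Im\zeta$ if $|\Re\zeta|\le3/4$, and is zero otherwise. Then $|v|<1$.

Beurling's estimate [GM, Ch. III] says that, in a simply connected domain $T$, the harmonic measure at $z$ of the part of $bT$ at distance at least $r$ from $z$ is at most $C(\operatorname{dist}(z,bT)/r)^{1/2}$.

Let $\zeta\in bL$ with $|\Re\zeta|\le1/2$ and $\Im\zeta>0$. By (5.1), the point $\Theta_s(\zeta)$ is within $C\varepsilon^\alpha$ of $bT$. It is at distance at least $c\omega^{1/\alpha}$ from the boundary points where the data differ from $1$. The lower side is analogous. The points $\pm1$ are within $3\varepsilon$ of $bT$, and at distance at least $1/4$ from the nonzero data. As $p\alpha>1/\alpha$, we obtain
$$\begin{gathered}\pm v(\Theta_s\zeta)\ge\tfrac12\quad\text{if }\zeta\in bL,\ |\Re\zeta|\le\tfrac12,\ \pm\Im\zeta>0,\\ |v(1)|,\ |v(-1)|\le\tfrac1{100}.\end{gathered}\tag{5.3}$$

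Let $\chi$ be holomorphic on $T$, with $\Im\chi=v$ and $\Re\chi(-1)=0$. By convexity, each point of $L_{2\varepsilon}$ is at hyperbolic distance at most $C/\varepsilon$ from $-1$ in $L_{3\varepsilon}$. Apply (5.2), and then the Schwarz–Pick lemma to the map $\chi\colon T\to\{|\Im z|<1\}$. This gives
$$|e^{\pm\chi}|\le M_0:=e^{C/\varepsilon}\quad\text{on }\Theta_s(L_{2\varepsilon}).$$

Next let $\zeta\notin L_{2\varepsilon}$. Following an outward normal of the convex set $L_\varepsilon$, we see that the hyperbolic distance from $\zeta$ to $\infty$ in the complement of $\overline{L_\varepsilon}$ is at most $C\log(1/\varepsilon)$. By (5.2), the same type of bound holds for $\Theta_s(\zeta)$ in the complement of $Y$. Hence the Green function $g_Y$ with pole at infinity is at least $\sigma:=\varepsilon^C$ outside $\Theta_s(L_{2\varepsilon})$.

Thus $e^\chi$ is holomorphic and bounded by $M_0$ on $Y\cup\{g_Y<\sigma\}$. Its Faber expansion $\sum a_jF_j$ on $Y$ (see [Ga]) therefore has $|a_j|\le M_0e^{-j\sigma}$. Moreover, $|F_j|\le16j$ on $Y$ for $j\ge1$. Indeed, if $\Psi$ is the exterior conformal map, then
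$$F_j(z)=\frac1{2\pi i}\int_{|t|=1+1/j}\frac{t^j\Psi'(t)}{\Psi(t)-z}\,dt\qquad(z\in Y),$$
and Koebe's theorem gives $|\Psi'(t)|(|t|-1)\le4|\Psi(t)-z|$.

The partial sum of degree $\nu$ consequently has error at most $CM_0\sigma^{-2}e^{-\nu\sigma/2}$ on $Y$. So there are a constant $C_4\ge2$, depending only on $\Theta$ and $p$, and a polynomial $q$ of degree at most $\omega^{-C_4}$, such that $|qe^{-\chi}-1|\le1/200$ on $Y$. In particular, $q$ has no zeros on $Y$, and it has a continuous argument there with
$$|\arg q-v|\le1/100.\tag{5.4}$$

*Step 3. A polynomial that is flat near the fractal.* Put $\ell=\lceil\omega^{-C_4}\rceil$. Fix an odd integer $k$ with $k\beta>C_4+1$, and let
$$A(w)=1+(w-1)^k(1+\gamma w),\qquad\gamma=1-2^{-k}.$$
Then $A(0)=A(-1)=0$ and
$$A'(w)=(w-1)^{k-1}\big(k-\gamma+\gamma(k+1)w\big).$$
Hence $A'(0)>0$, and $A>0$ on $(0,\infty)$. For small $\omega$, the only zero of $A$ in $\overline{\Sigma_\omega}\cup\{|\zeta|\le s\}$ is $0$. On this set we use the argument of $A$ that vanishes on the positive axis.

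For $|\zeta|\le s$ we have $|A-1|\le Cs^k$. By the choice of $k$,
$$\ell\,|\arg A|\le1/100\qquad(|\zeta|\le s).\tag{5.5}$$

We can write $wA'(w)/A(w)=\zeta^{k-1}H(\zeta)$, where $H$ is holomorphic near $[-1,1]$ and positive on $[-1,1]$. If $\zeta\in\overline L$ and $|\zeta|\ge s/2$, then $\zeta$ or $-\zeta$ has argument $O(\omega/s)$. As $k-1$ is even and $\omega/s\to0$, we get $\Re(wA'/A)\ge c|\zeta|^{k-1}$ at such points.

Integrate this along the circular arc from $|w|$ to $w=|w|e^{\pm i\omega}$. On this arc $\zeta$ moves by at most $\omega$, so
$$\pm\arg A(w)\ge c\,\omega|\zeta|^{k-1}\qquad(\arg w=\pm\omega,\ |\zeta|\ge s).\tag{5.6}$$

*Step 4. The polynomial $R$.* Let $\kappa=k+1$ and
$$R(w)=\Big(\frac{A(w)}{A'(0)\,w}\Big)^{\ell}\,\frac{q(\zeta)}{q(-1)}.$$
The pole of $q(\zeta)$ at $w=-1$ has order at most $\ell$, so it is cancelled by $A^\ell$. Since $q(1)\ne0$, the function $R$ is a polynomial of degree $k\ell$, and $R(0)=1$.

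The set $Y$ contains $\Theta_s(\overline L)$ and the discs $|\zeta\mp1|\le\varepsilon$. The nonzero zeros of $A$ are fixed points outside $\overline U$. This gives (i).

On $\overline U\setminus\{0\}$,
$$\ell\arg w+\theta(w)=\ell\arg A(w)+\arg q(\zeta)-\arg q(-1).$$
By (5.3) and (5.4), this differs from $\ell\arg A+v$ by at most $3/100$. Consider the point of $bU$ corresponding to $\Theta_s(\zeta')$, where $\zeta'\in bL$ and $\Im\zeta'>0$.

- If $|\Re\zeta'|\le1/2$, then $v\ge1/2$ by (5.3), and $\ell\arg A\ge-1/100$ by (5.5) and (5.6).
- If $|\Re\zeta'|>1/2$, then $v\ge-1$, and $\ell\arg A\ge c\ell\omega\ge2$ by (5.6), since $\ell\ge\omega^{-2}$.

In both cases $\ell\arg w+\theta(w)\ge1/4$. On the lower side, the same reasoning gives the opposite sign.

Finally, $\arg A(w)-\kappa\arg w\to0$ at infinity. Hence $\theta_\infty=\arg q(1)-\arg q(-1)$, which has modulus at most $4/100$. This proves (ii). Lemma 4.1 is proved, and with it Lemmas 3.1 and 2.1. ∎

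## 6. Short paths. Completion of the proofs

Let $\Omega=\{\rho<0\}\subset\mathbb C^N$ be a strictly pseudoconvex domain, where $\rho$ is now a strictly plurisubharmonic $C^2$ defining function near $\overline\Omega$. For a closed complex submanifold $X\subset\Omega$ of pure dimension $k\ge1$, put
$$V(t)=\operatorname{Vol}(X\cap\{\rho<-t\}),\qquad H(t)=\log(e+V(t/2))+\log(e+1/t).$$

**LEMMA 6.1.** *From each point $p\in X$ there starts a divergent path in $X$ of length at most*
$$C\int_0^{|\rho(p)|}\sqrt{H(t)/t}\;dt,$$
*where $C$ depends only on $\rho$.*

**Proof.** Let $t=-\rho(p)$. Let $d$ be the intrinsic distance from $p$ in $X$, and let $R_0\in(0,\infty]$ be the infimum of $d$ on $X\cap\{\rho\ge-t/2\}$. We show that
$$R_0\le C\sqrt{tH(t)}.\tag{6.1}$$
For $R<R_0$, the ball $\{d\le R\}$ is compact and lies in $\{\rho<-t/2\}$. All integrals and differential operators below refer to $X$.

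We first recall the lower bound for the volume of intrinsic balls. For $r<R_0$, put $I(r)=\int(r-d)^+$. Since $\Delta|z-p|^2=4k$ and $|z-p|\le d$, integration by parts gives
$$4kI\le2\int_{d<r}d=2(rI'-I).$$
Hence $I(r)/r^{2k+1}$ is nondecreasing. Comparing with its limit at $r=0$, we obtain
$$\operatorname{Vol}\{d<r\}=I'(r)\ge(2k+1)I(r)/r\ge c\,r^{2k}.\tag{6.2}$$

The Laplacian of $\rho$ on $X$ is a positive multiple of the trace of its Levi form on $TX$. So $\Delta\rho\ge\mu$ for some $\mu>0$ depending only on $\rho$. Let
$$\lambda=H(t)/t,\qquad u=e^{\lambda\rho},\qquad\alpha=\tfrac12\sqrt{\lambda\mu}.$$
Then $\Delta u\ge4\alpha^2u$. For a compactly supported Lipschitz function $\eta$,
$$0\le\int|\nabla(\eta u)|^2=\int|\nabla\eta|^2u^2-\int\eta^2u\,\Delta u,$$
and therefore $4\alpha^2\int\eta^2u^2\le\int|\nabla\eta|^2u^2$.

Take $\eta=(e^{-\alpha d}-e^{-\alpha R})^+$, where $R<R_0$. On $\{d<R\}$ we have $|\nabla\eta|^2\le2\alpha^2(\eta^2+e^{-2\alpha R})$. Since $u\le1$, it follows that
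$$\int\eta^2u^2\le e^{-2\alpha R}\,V(t/2).$$

Suppose that $R\ge t+1/\alpha$. On $\{d<t\}$ we then have $\eta\ge e^{-\alpha t}/2$ and $\rho\ge-Ct$. Using (6.2), we get
$$e^{2\alpha(R-t)}\le C\,e^{C\lambda t}\,t^{-2k}\,V(t/2)\le e^{CH(t)}.$$
So in all cases $R\le t+CH(t)/\alpha$. As $t$ is bounded, this proves (6.1).

Apply (6.1) successively at the levels $t_j=2^{-j}|\rho(p)|$, each time starting where the previous path ended. This gives a path of length at most $C\sum_j\sqrt{t_jH(t_j)}$ that meets all these levels. Since $H$ is nonincreasing, the sum is bounded by a constant times the stated integral. The construction stays in the closed set $X$, and its pieces have lengths tending to zero when the integral is finite, so the path is then divergent. If the integral is infinite, the bound is vacuous. ∎

**LEMMA 6.2.** *Let $E\subset\Omega$ be compact. There are $C,t_0>0$, depending only on $\rho$ and $E$, with the following property. If $f\in\mathcal O(\Omega)$ vanishes on a hypersurface $X$, and $f(z_0)\ne0$ for some $z_0\in E$, then*
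$$V(t)\le\frac Ct\,\log\frac{\sup_{\{\rho\le-t/2\}}|f|}{|f(z_0)|}\qquad(0<t\le t_0).$$

**Proof.** Let $\Gamma$ be the Green function of the Laplacian on $\{\rho<-t/2\}$, with pole $z_0$. Compare $\Gamma$, in a fixed boundary collar, with a small multiple of $e^{-C(\rho+t/2)}-1$, which is subharmonic there for large $C$. This shows that $\Gamma\ge ct$ on $\{\rho\le-t\}$, uniformly for small $t$ and $z_0\in E$.

By the Poincaré–Lelong formula, $\Delta\log|f|$ dominates $2\pi$ times the volume measure of $X$. By the Poisson–Jensen formula, $\int\Gamma\,\Delta\log|f|$ is at most the logarithm in the statement. The estimate follows. ∎

**Proof of Theorem 1.1(ii).** If $f$ is constant, (P) bounds $A_n$ by the length of one fixed path from $D_1$ to $bD_n$, and the assertion holds for small $c_n$.

Otherwise, by Sard's theorem, choose $p\in D_1$ such that $f(p)$ is a regular value. Choose $z_0\in D_1$ with $f(z_0)\ne f(p)$. Let $X=\{f=f(p)\}$ and $M_n=e^e+\sup_{D_n}|f|$. For $n\ge2$, apply Lemma 6.2 to $f-f(p)$, with $\Omega=D_n$ and $E=\overline D_1$. It gives
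$$V(t)\le C_n'\,\gamma\,t^{-1}\log M_n,$$
where $C_n'$ depends only on the exhaustion and $\gamma\ge1$ does not depend on $n$.

By Lemma 6.1, a path in $X$ of length at most $C_n''(\log\log M_n+\log\gamma)^{1/2}$ joins $p$ to $bD_n$. On this path $\Re f$ is constant. Since $\log\log M_n\ge1$, property (P) gives
$$A_n^2\le n\,(C_n'')^2\log\log M_n$$
for all large $n$. ∎

**Completion of the proof of Theorem 1.2.** We proved (a)⇒(b) in Section 2. If $f$ is as in (b), then $f$ is nonconstant, and the level set of a regular value $w$ taken by $f$ is a complete hypersurface. The function $(f-w)/(1+|w|)$ gives (c).

Take $\Omega=D$, so that $-\rho$ is comparable to $\delta$. If $f$ and $X$ are as in (c), Lemma 6.2 gives
$$\operatorname{Vol}(X\cap\{\delta>t\})=O\big(e^{h(c_2t)}/t\big),\tag{6.3}$$
where $c_2>0$ depends only on $D$. Condition (a) is invariant under rescaling of $t$. Applying (a)⇒(c) to $h(t/c_2)$ therefore proves (a)⇒(d).

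Finally, either (c) or (d) yields a complete $X$ with
$$H(t)\le C\big(h(ct)+\log(e+1/t)\big)\quad\text{for small }t.$$
If (a) failed, Lemma 6.1 would give a divergent path of finite length in $X$. So both (c) and (d) imply (a). ∎

**Proof of Corollary 1.1.** Let $q$ be a point of $bD$ farthest from the origin. Near $q$ the boundary is strictly convex. Hence there is a strictly pseudoconvex domain $\Omega\subset D$ that coincides with $D$ in a ball about $q$. Since $h$ is nonincreasing, (1.1) also holds with the distance to $b\Omega$ in place of $\delta$.

Fix $z_0,z_1\in\Omega$ with $f(z_0)\ne f(z_1)$. For every $w\in\mathbb C$,
$$\max_i|f(z_i)-w|\ge c(1+|w|).$$
Applying Lemma 6.2 to $f-w$, we see that all regular level sets in $\Omega$ satisfy $V(t)\le Ce^{h(ct)}/t$ for small $t$, with constants independent of $w$.

Choose points $p\in\Omega$ tending to $q$ such that each $f(p)$ is a regular value of $f$ on $D$. By Lemma 6.1, the level set through $p$ contains a path from $p$ to $b\Omega$ whose length tends to zero as $p\to q$. For $p$ close to $q$, this path ends on $bD$. The corresponding level set is not complete. ∎
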